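# A real-analytic Jordan curve in ℝ³ that bounds a continuum of minimal discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a regular real-analytic Jordan curve in ℝ³ that bounds a closed one-parameter family of pairwise inequivalent minimal discs, each with one interior branch point. This answers the finiteness question for the classical Plateau problem in the negative, for smooth as well as analytic contours.

## 1. Introduction

A *minimal disc spanning* a Jordan curve Γ ⊂ ℝ³ is a solution of Plateau's problem in the classical sense. It is a continuous map $X:\overline{\mathbb D}\to\mathbb R^3$, harmonic and weakly conformal in $\mathbb D$, that maps $\partial\mathbb D$ homeomorphically onto Γ. Branch points are allowed. Two discs are *equivalent* if they differ by a conformal or anticonformal automorphism of $\mathbb D$.

The variational theory of Morse–Tompkins, Shiffman and Struwe [S], extended by Kim [K] to annuli in manifolds, bounds the number of minimal surfaces from below. The opposite question is whether a smooth, or at least an analytic, Jordan curve bounds only finitely many minimal discs. Finiteness was expected; see [BT1] and the discussions in [Bö, N]. To my knowledge, the best previous results are the following.

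**Finiteness results.**
- An analytic Jordan curve bounds finitely many discs of least area (Tomi [T]).
- An open dense set of curves bound finitely many minimal discs (Böhme–Tromba [BT2]).
- An analytic Jordan curve of total curvature at most 6π bounds finitely many minimal discs (Beeson [Be1], extending Nitsche).

**Examples.**
- For each $n$, some smooth curve bounds at least $n$ branched minimal discs (Böhme [Bö]).
- Infinitely many minimal surfaces occur for a curve with a singular point [C], and for a great circle in $S^3$ (Bernstein–Ketover [BK] obtain unbounded genus).
- Continua occur for an analytic curve in ℝ⁴ (Morgan [M1]), and for unions of four or three coaxial circles in ℝ³ (Morgan [M2], Gulliver–Hildebrandt [GH]). These continua are orbits of a rotation group of the contour. That mechanism is unavailable for one Jordan curve in ℝ³.

**Theorem.** *There are a regular real-analytic Jordan curve Γ ⊂ ℝ³ and a real-analytic loop $\theta\mapsto X_\theta\in C^2(\overline{\mathbb D},\mathbb R^3)$, $\theta\in\mathbb R/2\pi\mathbb Z$, of pairwise inequivalent minimal discs spanning Γ. They all have the same area. Each is an immersion of the closed disc except at one simple interior branch point.*

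The discs are not area minimizing. The theorem does not decide the finiteness question restricted to immersed discs, or to relative minima of area (see [Be2]).

**Plan.** A doubly covered curve bounds a two-parameter family of doubly covered minimal discs, indexed by the position of the branch point. We separate the two strands of the curve so that a circle of these discs survives. Section 2 does this to first order.

The exact problem reduces to one functional equation $B(\theta)=0$. Its linearization with respect to Γ is infinitely smoothing for real θ. We therefore continue the family to complex θ, until the branch point reaches the edge of the domain of holomorphy of Γ. There the linearization is a small perturbation of a half-order integration. A pinched contour makes this quantitative, and Newton's method finishes the proof.

Perturbing a doubly covered curve is an idea I take from the work of Böhme and Tromba. I also use the holomorphic description of Jacobi fields (compare [MR]), Lewy's continuation by an ODE [L], and Newton's method with an approximate inverse (compare [Z]).

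**Notation.** The dot product on ℂ³ is complex bilinear. We write
$$\sigma=e^{is/2},\qquad w=\sigma^2,\qquad \partial=w\,\frac{d}{dw},\qquad \tau=e^{i\theta/2},\qquad \varphi^\vee(\sigma)=\varphi(1/\sigma).$$
A function on $|\sigma|=1$ has an expansion $\varphi=\sum\varphi_\nu w^\nu$ with $\nu\in\frac12\mathbb Z$. It is *antiperiodic* if only $\nu\in\mathbb Z+\frac12$ occur.

## 2. A linear problem on a branched double cover

For $0<a<1$ and odd $j\ge1$, let $\mathcal G_j(a)$ be the space of two-valued functions
$$g=w^{-3}(w-a)^{j/2}u(w),\qquad u\text{ holomorphic in }\mathbb D,$$
whose Laurent coefficients $g^{(n)}$ at $w=0$ vanish for $n=-2$ and $n=1$. Whenever we use boundary values, they exist and are antiperiodic functions of σ. Note that $\partial\mathcal G_{j+2}\subset\mathcal G_j$.

**Lemma 1.** *There are $r\in(0,1)$, $\beta_0\in(2,3)\setminus\{\frac52\}$ and $H\in\mathcal G_7(r)\setminus\mathcal G_9(r)$, holomorphic across the unit circle and real on $(r,1)$, with the following properties. Put $D=\partial-\beta_0$ and $G=(\partial^2-\frac14)DH$.*

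*(a) $G^\vee=G$, $G_{1/2}=0$, and $G_\nu\ne0$ for $\nu=\frac32,\frac52,\dots$ Moreover $G_\nu=c\,r^\nu\nu^{-3/2}(1+O(1/\nu))$ with $c\neq0$.*

*(b) If $g,h\in\mathcal G_5(r)$ and $Dg+(Dh)^\vee=0$ on the circle, then $g=h=0$.*

*(c) $DH-(DH)^\vee$ is a nonzero multiple of $\sin(s/2)$.*

*Proof.* **Step 1: a generating function.** For $y=\frac12(r+1/r)>1$, put $Q=y-\cos s$ and $M=\cos(s/2)\,Q^{5/2}$. Differentiation gives
$$(y^2-1)M_{yy}-(5y-1)M_y+9M=\partial^2M.$$
Near $w=0$, $M$ is a fixed constant times
$$w^{-3}(1+w)(1-2yw+w^2)^{5/2}=\sum p_n(y)w^n.$$
The coefficients we need satisfy
$$p_{-2}=1-5y,\qquad p_1=-\tfrac58(y^4+4y^3-6y^2+12y-3),$$
$$p_2=-\tfrac18(3y^5+5y^4-10y^3-30y^2+15y-15),$$
$$p_3(1)=-1,\qquad p_3'=-\tfrac{15}8(y+1)(y^2-1)^2.$$
The Wronskian of $p_{-2}$ and $p_1$ is a nonzero multiple of $\omega(y)=5y^4+12y^3-14y^2+4y+1$, and
$$\omega(y)>0>\omega(-y)\qquad(1<y\le3).\tag{1}$$

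**Step 2: convexity.** For $\nu=\frac12,\frac32,\dots$, let $h_\nu(y)=M_\nu$. Also put $h_2=5y-1$ and $h_3=1$. Each $h_\nu$ solves
$$(y^2-1)h''-(5y-1)h'+(9-\nu^2)h=0$$
and behaves like a nonzero multiple of $y^{3-\nu}$ at infinity. Clearly $h_{1/2}>0$.

Put $u_\nu=h_\nu/h_{1/2}$ and $p=h_{1/2}^2(y-1)^{-2}(y+1)^{-3}$. Then $p$ is bounded at infinity and
$$(pu_\nu')'=(\nu^2-\tfrac14)\,\frac{pu_\nu}{y^2-1}.$$
Hence $-pu_\nu u_\nu'(y)=E_\nu(u_\nu)$, where
$$E_\nu(u)=\int_y^\infty p(z)\Big(u'^2+(\nu^2-\tfrac14)\frac{u^2}{z^2-1}\Big)dz.$$
So $u_\nu$ has no zeros. Integration by parts shows that $u_\nu/u_\nu(y)$ is the unique minimizer of $E_\nu$ among the functions $u_{\nu'}/u_{\nu'}(y)$. The minimum is $-pu_\nu'/u_\nu$, and $E_\nu$ is affine in $\nu^2$. Therefore $\Lambda_\nu=h_\nu'/h_\nu$ is a strictly convex function of $\nu^2$ on our set of indices.

**Step 3: choice of $r$.** Let ℓ be the affine function, depending on $y$, with
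$$\ell(1)=p_1'/p_1,\qquad \ell(4)=p_{-2}'/p_{-2}=\Lambda_2.$$
The function $h_{1/2}$ is $C^2$ on $[1,\infty)$. At $y=1$, elementary integrals give $h_{1/2}'/h_{1/2}=35/16$ and $h_{1/2}''/h_{1/2}=525/128$.

Thus $\Lambda_{1/2}$ and $\ell(\frac14)=\frac54\ell(1)-\frac14\ell(4)$ both equal $35/16$ at $y=1$. Their $y$-derivatives there are $-175/256$ and $-220/256$, respectively. At $y=3$ we have $Q\ge2$, so
$$\Lambda_{1/2}\le\tfrac54<\tfrac{75}{56}=\ell(\tfrac14).$$
We can therefore fix $y\in(1,3)$ with $\Lambda_{1/2}=\ell(\frac14)$. This fixes $r$. By convexity, $\Lambda_\nu\ne\ell(\nu^2)$ for $\nu=\frac32,\frac52,\dots$, and $\ell(9)<\Lambda_3=0$.

Define
$$G=M_y-\ell(\partial^2)M.$$
The choice of ℓ gives $G\in\mathcal G_1$. By (1), ℓ is not constant, so $G\notin\mathcal G_3$. Since $G_\nu=h_\nu(\Lambda_\nu-\ell(\nu^2))$, we obtain (a). The asymptotic formula is Darboux's formula for the square-root singularity at $w=1/r$.

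**Step 4: choice of $\beta_0$.** For $g\in\mathcal G_j$, let $\Pi_g(z)$ be the meromorphic continuation of $\int_0^r g\,w^{-z-1}dw$. Its principal parts are $g^{(n)}/(n-z)$. For $z\notin\mathbb Z$, near $w=0$,
$$w^z\int_r^w g\,w^{-z-1}dw=\sum\frac{g^{(n)}w^n}{n-z}-\Pi_g(z)w^z.$$
So if $\Pi_g(z)=0$, then $g=(\partial-z)h$ with $h\in\mathcal G_{j+2}$, and $\Pi_g(z')=(z'-z)\Pi_h(z')$.

For half-integers ν, collapsing the unit circle onto $[0,r]$ shows that $\Pi_G(\nu)$ is a nonzero multiple of $G_\nu$. Thus $\Pi_G(\pm\frac12)=0\ne\Pi_G(\frac52)$.

Up to the fixed constant of Step 1, $\Pi_G$ is real on the real axis, and
$$G^{(2)}=p_2'-\ell(4)p_2=-\frac{15(y+1)(y^2-1)^2}{2(5y-1)}<0,\qquad G^{(3)}=p_3'-\ell(9)p_3<0.$$
So $\Pi_G$ has opposite infinite limits at the ends of $(2,3)$. Let $\beta_0$ be a zero in this interval. Dividing $G$ successively by $\partial-\beta_0$ and $\partial\mp\frac12$ gives $H$.

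**Step 5: injectivity.** Suppose $Dg=-(Dh)^\vee$. By Liouville's theorem, $Dg/Q^{3/2}$ is a combination of $w^{\pm1/2}$ and $w^{\pm3/2}$. The even and odd parts of $Dg$ under ∨ are $\frac12D(g\mp h)\in\mathcal G_3$. They have the forms
$$\cos(s/2)(c_1Q^{5/2}+c_2Q^{3/2}),\qquad \sin(s/2)(c_3Q^{5/2}+c_4Q^{3/2}).$$
The conditions at $w=0$ are two linear systems, whose determinants are nonzero multiples of $\omega(y)$ and $\omega(-y)$. By (1), $Dg=Dh=0$, which gives (b).

Finally, $DH-(DH)^\vee$ is odd under ∨ and is annihilated by $\partial^2-\frac14$. It is nonzero by (b). This proves (c). ∎

With sums over $\nu\in\mathbb Z+\frac12$, define
$$g_*=(\partial^2-\tfrac14)H,\qquad l_\nu=\frac{\nu(\nu^2-9)}{\nu^2-\beta_0^2}\,G_\nu,$$
$$L^-(\varphi)=\sum l_\nu\varphi_\nu,\qquad L^+(\varphi)=\sum\nu\, l_\nu\varphi_\nu.$$
Then $g_*\in\mathcal G_3\setminus\mathcal G_5$, $Dg_*=G$, and $L^\pm(\varphi^\vee)=\pm L^\pm(\varphi)$.

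**Lemma 2.** *If $g\in\mathcal G_3(r)$, then $L^-(Dg)=0$, and $L^+(Dg)=0$ if and only if $g\in\mathcal G_5(r)$. Moreover $L^-(H)\ne0$.*

*Proof.* Consider
$$\langle g,h\rangle=\frac1{2\pi i}\oint(\partial+3)g\;d\big((\partial+3)h\big)=\sum\nu(9-\nu^2)g_{-\nu}h_\nu.$$
At $w=0$, both $(\partial+3)g$ and $(\partial+3)h$ have at most a simple pole and no $w^1$ term. So the only residue is at $w=r$. The first assertions follow by counting orders of vanishing there, since
$$\langle g_*,g\rangle=L^-(Dg),\qquad \langle\partial g_*,g\rangle=-L^+(Dg).$$
Also $(\partial+3)g_*\sim c(w-r)^{1/2}$ with $c$ real and nonzero. Hence $L^+(G)=-c^2r/4<0$.

For $|\nu|\ge\frac32$, put $c_\nu=\nu^2(\nu^2-9)G_\nu^2/(\nu^2-\beta_0^2)^2$. Then
$$(9-\beta_0^2)\sum c_\nu=L^+(G)-\sum l_\nu^2<0,\qquad L^-(H)=\sum\frac{c_\nu}{\nu^2-\frac14}.$$
Since $H\in\mathcal G_5$,
$$0=L^+(DH)=\sum c_\nu-(\beta_0^2-\tfrac14)L^-(H).$$
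Hence $L^-(H)<0$. ∎

## 3. The complexified Plateau problem

### Two contours

For complex $a$ near $r$, put
$$\sigma(t)=\tau\Big(\frac{a+t^2}{1+at^2}\Big)^{1/2},\qquad\sigma(1)=\tau.$$
We use two contours $K$. Each has an inside $U_+$ and an outside $U_-\ni\infty$.

The *round contour* is $|t|=1$.

For the *pinched contour*, put $u(t)=\big((1+t^2/r)/(1+rt^2)\big)^{1/2}$. The set $\{|u|<1\}$ consists of two lobes about $\pm i\sqrt r$, each with a right angle at 0. In the upper lobe, choose a smooth simple loop from 0 to 0 around $i\sqrt r$. Take it symmetric about the imaginary axis, and meeting that axis at angle π/6 at 0. Let $K$ be this loop together with its negative.

We regard the pinched contour as the boundary circle of the simply connected domain $U_-$. The origin then occurs twice, as $v_+$ (seen from the right) and $v_-$ (seen from the left). The functions σ and $u$ are single-valued on $K$, and for some $c_0\in(0,1)$,
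$$u(v_\pm)=\pm1,\qquad c_0\le|u(t)|\le1-c_0|t|^2.\tag{2}$$

Fix
$$T_*=2/c_0,\qquad R_0=2T_*/\sqrt r,\qquad T=4R_0/\sqrt r,$$
$$\mathbb A_0=\{R_0^{-1}<|\sigma|<R_0\},\qquad \mathbb A=\{(4T)^{-1}\le|\sigma|\le4T\}.$$
We use the round contour for $\frac12\le|\tau|\le2$ and the pinched contour for $\frac32\le|\tau|\le3T$.

### Function spaces

Let $\mathcal A$ consist of the functions $g$ on $K$ with $g,g_t\in C^{1/2}(K)$. Let $\mathcal A_\pm$ consist of those which, together with $g_t$, extend holomorphically to $U_\pm$ and continuously up to the boundary. For $\mathcal A_+$ this includes equal values of $g$ and of $g_t$ at $v_+$ and $v_-$. Then
$$\mathcal A=\mathcal A_++\mathcal A_-,\qquad \mathcal A_+\cap\mathcal A_-=\mathbb C.$$

For the round contour this is the Plemelj–Privalov theorem. For the pinched contour, first subtract an element of $\mathcal A_-$ with the same values and derivatives at $v_\pm$. The functions $1$ and $(t-i\sqrt r)^{-1}$, and their products with $\big(\frac{t+i\sqrt r}{t-i\sqrt r}\big)^{1/2}$, suffice for this. Then apply the same theorem on each loop, to the remainder and its derivative.

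Define the Banach algebras
$$\mathcal B=\{Y\in C(K):t^{-1}Y_t\in\mathcal A\},\qquad \mathcal B_+=\{Y\in\mathcal B:t^{-1}Y_t\in\mathcal A_+\},$$
$$\mathcal B_-=\{Y\in\mathcal B:t^{-1}Y_t\in\mathcal A_-,\ Y_t=O(t^{-3})\text{ at }\infty\}.$$
The sum map $\mathcal B_+\times\mathcal B_-\to\mathcal B$ has index $-1$. Its kernel comes from the constants. Its range is cut out by the vanishing of the $t^{-1}$ and $t^{-3}$ coefficients of the $\mathcal A_-$ part of $t^{-1}Y_t$.

### The base surface

Put
$$\mathsf R=\operatorname{diag}(1,-1,-1),\qquad n(\zeta)=\tfrac12\big(1+\zeta^2,\,-i(1-\zeta^2),\,-2i\zeta\big),\qquad\tilde n=\mathsf Rn.$$
Then
$$n\cdot n=n\cdot n'=0,\qquad n'\cdot n'=-1,\qquad n(\zeta)\cdot\tilde n(\tilde\zeta)=\tfrac12(1+\zeta\tilde\zeta)^2.$$

For β near $\beta_0$ and small η, put
$$\rho=\sqrt{\frac{3+\beta}{3-\beta}},\qquad\zeta=\frac\eta w+\rho w^3,\qquad\tilde\zeta(w)=\zeta(1/w),$$
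$$\Phi_0=\int_0^w m(w)\,w^2\,n(\zeta)\,dw,\qquad\tilde\Phi_0(w)=\mathsf R\Phi_0(1/w).$$
Here $m$ has real Taylor coefficients and is holomorphic without zeros near $|w|\le(4T)^2$. For $\eta\ne0$, $d\Phi_0/dw$ has no zeros there. From now on $n=n(\zeta)$ and $\tilde n=\tilde n(\tilde\zeta)$.

**Lemma 3.** *We can choose $m$ so that $2\operatorname{Re}\Phi_0$ embeds the circle $|w|=1$ for all real $(\eta,\beta)$ near $(0,\beta_0)$.*

*Proof.* It suffices to get injectivity at $(0,\beta_0)$. For $w_1\ne w_2$ on the circle, consider the linear map $m\mapsto\operatorname{Re}(\Phi_0(w_1)-\Phi_0(w_2))$. Let the real vector $v$ annihilate its range.

Testing with $m=w^j$ gives a relation among the sequences $w_1^j,\bar w_1^j,w_2^j,\bar w_2^j$, with coefficients rational in $j$. Distinct exponentials are linearly independent over the rational functions, and the components of $n(\rho w^3)$ are linearly independent. We conclude that:

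- $v=-\mathsf Rv$ if $\{w_1,w_2\}=\{\pm1\}$;
- $v=\mathsf Rv$ if $w_2=\bar w_1$;
- $v=0$ otherwise.

These three sets of pairs have dimensions 0, 1, 2, and the linear map has ranks 1, 2, 3 on them. By the Sard and Baire theorems, a generic $m$ near 1 works. ∎

As functions of σ, put
$$\gamma_0=\Phi_0+\tilde\Phi_0,\qquad \Psi_0=\Phi_0-\tilde\Phi_0.$$
On $|\sigma|=1$, $\gamma_0$ covers an embedded curve $\Gamma_0$ twice. The unit normal of the base surface along it is
$$N=i\Big(n'-\frac{2\tilde\zeta\, n}{1+\zeta\tilde\zeta}\Big)=-i\Big(\tilde n'-\frac{2\zeta\,\tilde n}{1+\zeta\tilde\zeta}\Big).\tag{3}$$
Define vector fields, holomorphic on $\mathbb A$ for small η, by
$$V_0=\sin\tfrac s2\;N+\cos\tfrac s2\;\partial\Psi_0,\qquad e^+=\cos\tfrac{3(s-\theta)}2\;N,\qquad e^-=\sin\tfrac{3(s-\theta)}2\;N.$$
Write $b\cdot e=b^+e^++b^-e^-$. On the unit circle, $V_0$ is antiperiodic, normal to $\Gamma_0$ and nowhere zero. Also $N\cdot V_0=\sin\frac s2$.

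Call a map $V$ *admissible* if
$$V(1/\bar\sigma)=\overline{V(\sigma)},\qquad V(1/\sigma)=\mathsf RV(\sigma).$$
Both $\gamma_0$ and $V_0$ are admissible, while $N(1/\sigma)=-\mathsf RN(\sigma)$.

### Complex discs

A *complex disc* is a triple $(\Phi,\tilde\Phi,x)\in\mathcal B_+^3\times\mathcal B_-^3\times\mathcal B$, with $x$ near σ, such that
$$\Phi_t\cdot\Phi_t=\tilde\Phi_t\cdot\tilde\Phi_t=0,\qquad\oint_K\log(x/\sigma)\,\sigma^{j-1}d\sigma=0\quad(j=0,\pm2).\tag{4}$$
We identify $(\Phi,\tilde\Phi)$ with $(\Phi+c,\tilde\Phi-c)$, and write $\Psi=\Phi-\tilde\Phi$. The disc *spans* γ if $\Phi+\tilde\Phi=\gamma(x)$.

For every $(\tau,a)$, the *trivial disc* $(\Phi_0,\tilde\Phi_0,\sigma)$ spans $\gamma_0$.

## 4. Solving up to two obstructions

The linearized problem at the trivial disc, with data $Y\in\mathcal B^3$ and two extra unknowns $b^\pm\in\mathbb C$, is
$$\begin{gathered}P+\tilde P-\gamma_0'\chi=Y+b\cdot e,\\ n\cdot P_t=\tilde n\cdot\tilde P_t=0,\qquad\oint_K\chi\,\sigma^{j-2}d\sigma=0\quad(j=0,\pm2).\end{gathered}\tag{5}$$

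**Lemma 4.** *On either contour, let $(a,\beta)$ lie in a fixed small complex neighbourhood of $(r,\beta_0)$, and let $\eta\ne0$ be small. Then (5) has a unique solution. The bounded linear maps that send $Y$ to $b$ and to*
$$k=\frac d{d\sigma}\big(P-\tilde P-\Psi_0'\chi\big)\in\mathcal A^3$$
*are holomorphic in the parameters and extend holomorphically to $\eta=0$.*

*Proof.* **Normal variables.** Put
$$F=i\,n\cdot P,\qquad f=i\,n'\cdot P,\qquad\tilde F=-i\,\tilde n\cdot\tilde P,\qquad\tilde f=-i\,\tilde n'\cdot\tilde P.$$
The condition $n\cdot P_t=0$ says that $dF=f\,d\zeta$. The function $f$ satisfies the conditions defining $\mathcal B_+$, except for possible simple poles at the two points where $w=0$. It has no $w^1$ term at those points, because $f\,d\zeta$ has no residue.

Conversely, every such pair $(f,F)$ arises from
$$P=ifn'-iFn''+\lambda n.$$
Here we choose $\lambda\in\mathcal B_+$ with $\lambda=2i(F-f\zeta)/\zeta^2+O(w^2)$ at the two points. Since $2F/\zeta-f$ is regular there, all poles of $P$ cancel.

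The pair $(f,F)$ determines $P$ up to adding $v\,d\Phi_0/dw$ with $v\in\mathcal B_+$. The same statements hold on the other side, with $1/w$ in place of $w$.

By (3), the normal component of (5) is
$$f+\tilde f-\frac{2(\tilde\zeta F+\zeta\tilde F)}{1+\zeta\tilde\zeta}-N\cdot(b\cdot e)=N\cdot Y.\tag{6}$$
This equation, and the conditions just imposed on its unknowns, make sense at $\eta=0$ and depend holomorphically on the parameters.

The operator in (6) has index 3. Indeed, the sum map has index $-1$. On each side, the two poles and the two conditions cancel. The two integration constants and $b^\pm$ add 4. The terms containing $F$ and $\tilde F$ are compact.

**The kernel at $(\eta,a,\beta)=(0,r,\beta_0)$.** For $\eta=0$, write $F=3\zeta g$ and $\tilde F=3\tilde\zeta\tilde g$. Then $f=(\partial+3)g$ and $\tilde f=(3-\partial)\tilde g$, and (6) becomes
$$(\partial-\beta)g-(\partial+\beta)\tilde g=N\cdot(Y+b\cdot e).\tag{7}$$

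Suppose $Y$ is holomorphic in σ. Then a solution on the pinched contour extends to a solution on the round contour. Indeed, (7) continues $(\partial-\beta)g$ to the region between the contours, and the singularity at $t=0$ is removable. Integrating this linear ODE continues $g$.

So take $Y=0$ on the round contour, and rescale $w$ so that $\tau=1$. The periodic part of $g$ involves the powers $w^{-3},w^{-1},1,w^2,w^3,\dots$, and that of $\tilde g$ involves their reciprocals. Only $1$ and $w^{\pm3}$ occur in both lists. They give a three-dimensional kernel.

The antiperiodic parts are $g$ and $\tilde g=h^\vee$, with $g,h\in\mathcal G_5(r)$. They satisfy
$$Dg+(Dh)^\vee=b^+\cos\tfrac{3s}2+b^-\sin\tfrac{3s}2.$$
Apply $L^\pm$. Lemma 2 and $l_{3/2}\ne0$ give $b=0$, and Lemma 1(b) gives $g=h=0$.

Thus the operator in (6) is surjective with three-dimensional kernel, and this persists for nearby parameters. That kernel comes from $(P,\tilde P)=(c,-c)$, which we have factored out.

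**The tangential part.** What remains of the data in (5) has the form $A\,\partial\Phi_0+\tilde A\,\partial\tilde\Phi_0$ with $A,\tilde A\in\mathcal B$. We must solve
$$v/w-2\chi/\sigma=A,\qquad-w\tilde v-2\chi/\sigma=\tilde A,\qquad v\in\mathcal B_+,\ \tilde v\in\mathcal B_-.$$
Multiplying by $(a+t^2)(1+at^2)$ and using $\mathcal A=\mathcal A_++\mathcal A_-$ shows that
$$w^{-1}\mathcal B_++w\mathcal B_-=\mathcal B,\qquad w^{-1}\mathcal B_+\cap w\mathcal B_-=\operatorname{span}\{w^{-1},1,w\}.$$
So a solution exists, and the three normalizations make it unique.

**Extension to $\eta=0$.** Put $\xi=P-\chi\,d\Phi_0/d\sigma$. Then
$$k=\frac d{d\sigma}(2\xi-Y-b\cdot e),$$
$$i\,n\cdot\xi=F,\qquad i\,n'\cdot\xi=f,\qquad\tilde n\cdot\xi=\tilde n\cdot(Y+b\cdot e)-i\tilde F.\tag{8}$$
Since $n,n',\tilde n$ form a basis, $k$ is determined by the solution of (6), also at $\eta=0$. ∎

Regard the null conditions in (4) as equations for $d\Phi/dw$ and $d\tilde\Phi/d(1/w)$, with values in $\mathcal A_+$ and $\mathcal A_-$. For $\eta\neq0$ their linearizations are surjective, since the components of $d\Phi_0/dw$ have no common zero.

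The holomorphic implicit function theorem now applies. For $\eta\ne0$, for ε small in terms of η, and for $z\in\mathcal B^3$ with $\|z\|\le1$, there are a complex disc and $b\in\mathbb C^2$ with
$$\Phi+\tilde\Phi=\gamma_0(x)+\varepsilon\big(V_0(x)+z+b\cdot e(x)\big).\tag{9}$$
The solution $(\Phi,\tilde\Phi,x,\varepsilon b)$ is unique in a neighbourhood of the trivial one that does not depend on ε. Define
$$k=\varepsilon^{-1}\big(\Psi_t/x_t-\Psi_0'(x)\big)\in\mathcal A^3,\qquad J(W)=\frac1i\oint_KW(x)\cdot k\,dx.$$
Derivatives of $J$ are always taken with the vector field $W$ held fixed.

Let first $\varepsilon\to0$ and then $\eta\to0$. By Lemma 4, the holomorphic maps $(z,\tau,a,\beta)\mapsto(x,b,k)$ converge uniformly. Hence they converge with all derivatives on slightly smaller parameter sets. We call the limit the *model* and mark it with a superscript 0. It is given by $x^0=\sigma$ and by (7) and (8) with $Y=V_0+z$.

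**Lemma 5.** *In the model with $z=0$,*
$$b^+=\sin\tfrac\theta2\;B^+(a,\beta),\qquad b^-=\cos\tfrac\theta2\;B^-(a,\beta).$$
*At $(a,\beta)=(r,\beta_0)$ we have*
$$B^\pm=0,\qquad\partial_aB^-=0,\qquad\partial_aB^+\ne0,\qquad\partial_\beta B^-\ne0.$$
*At this point there is also a constant $c\ne0$ such that, for holomorphic $W$,*
$$\partial_\theta J^0(W)=c\,\sin\tfrac\theta2\sum_\nu l_\nu\,(N\cdot W)_\nu\,e^{i\nu\theta}.\tag{10}$$

*Proof.* By analytic continuation we may take θ real and use the round contour. In the variable $s'=s-\theta$, the data in (7) are
$$\sin\tfrac\theta2\cos\tfrac{s'}2+\cos\tfrac\theta2\sin\tfrac{s'}2.$$
Parity in $s'$ gives the form of $b^\pm$.

By Lemma 1(c), the data $\sin\frac{s'}2$ have the solution $(g,\tilde g)=c(H,-H^\vee)$ with $b=0$. Twice its $s'$-derivative solves the problem for $\cos\frac{s'}2$. So $B^\pm=0$.

Differentiate the two solutions in $a$, at fixed $w$. In both cases $\partial_ag\in\mathcal G_3$, and applying $L^-$ gives $\partial_aB^-=0$. For the cosine data, $g$ is a multiple of $\partial H\in\mathcal G_5\setminus\mathcal G_7$. So $\partial_ag\notin\mathcal G_5$, and applying $L^+$ gives $\partial_aB^+\ne0$. Differentiating in β and applying $L^-$ shows that $\partial_\beta B^-$ is a nonzero multiple of $L^-(H)$.

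Now differentiate the solution for $V_0$ in θ, at fixed $s$. The result is a nonzero constant times $\sin\frac\theta2\,(g_*,-g_*^\vee)$, written in the variable $s'$. This pair has zero boundary data.

For such a pair, the vector ξ of (8) satisfies $n\cdot d\xi=\tilde n\cdot d\xi=0$. So $\partial\xi$ is a multiple of $N$. Moreover
$$N\cdot\xi=Dg,\qquad\partial N=\frac{2i(\tilde n\,\partial\zeta-n\,\partial\tilde\zeta)}{(1+\rho^2)^2}.$$
Hence
$$N\cdot\partial\xi=\partial Dg-\tfrac12(9-\beta_0^2)(g+\tilde g).$$
For $(g,\tilde g)=(g_*,-g_*^\vee)$ this equals $\sum l_\nu e^{i\nu s'}$, which gives (10). ∎

## 5. Reduction to one equation

From now on η, ε and β are real. Let $\mathcal V$ be the real Banach space of admissible $C^{10}$ maps $\mathbb A\to\mathbb C^3$ that are holomorphic on $\mathbb A_0$.

The letter ϑ denotes any quantity that becomes arbitrarily small when $\|V\|_{\mathcal V}+|\beta-\beta_0|+|\eta|$ is small and ε is small in terms of η. Constants $C$ and $c$ do not depend on $V,\beta,\eta,\varepsilon$.

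We want $z=V\circ x$ in (9). On the pinched contour, a nonholomorphic $V$ can destroy the matching conditions at $v_\pm$. Still, $V\circ x$ lies in the space of functions with $t^{-1}Y_t\in C^{1,1/2}$ on each of the two closed arcs, and $\mathcal B^3$ has finite codimension in that space. Fix a bounded projection pr onto $\mathcal B^3$ that commutes with $Y(t)\mapsto Y(-t)$ and $Y(t)\mapsto\mathsf R\overline{Y(\bar t)}$. On the round contour let pr be the identity.

For small $V$, the equation
$$z=\operatorname{pr}(V\circ x)$$
is a contraction. Its solution is $C^3$ in $(V,\tau,a,\beta)$, with uniform bounds. Wherever $V$ is holomorphic near $x(K)$, the projection has no effect. The solution is then holomorphic in $(\tau,a)$, and the disc spans
$$\gamma=\gamma_0+\varepsilon(V_0+V+b\cdot e).$$
This is always so on the round contour.

**The two contours agree for $\frac32\le|\tau|\le2$.** On the round contour, (4) gives Lewy's equation
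$$x_t=\frac{2\,\gamma'(x)\cdot\Phi_t}{\gamma'(x)\cdot\gamma'(x)}.$$
For the trivial disc, its solution σ extends over the region between the contours, up to and including $v_\pm$, with values in $\mathbb A_0$. By continuous dependence, so does $x$ for small ε, and $x_t=O(t)$ at $v_\pm$.

Extend $\tilde\Phi$ as $\gamma(x)-\Phi$. This gives a solution on the pinched contour close to the trivial disc. By uniqueness it is the solution constructed there. So $b$, and $J(W)$ for holomorphic $W$, do not depend on the contour.

**Symmetries.** By uniqueness, each of the following substitutions carries our solutions to our solutions.

| Parameters | New disc | New $b^\pm$ |
|---|---|---|
| $(-\tau,a)$ | $(\Phi,\tilde\Phi,x)(-t)$ | $-b^\pm$ |
| $(\bar\tau,\bar a)$ | $(\mathsf R\bar\Phi,\mathsf R\bar{\tilde\Phi},\bar x)(\bar t)$ | $\mp\overline{b^\pm}$ |
| $(1/\tau,a)$, round contour | $(\mathsf R\tilde\Phi,\mathsf R\Phi,1/x)(1/t)$ | $\mp b^\pm$ |

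In particular $b^+$ vanishes at $\tau=\pm1$, so $b^+/\sin\frac\theta2$ is regular. Since $\partial_aB^+\ne0$, we can solve $b^+/\sin\frac\theta2=0$ for $a$ near $r$. Substitute this value of $a$ everywhere, and put
$$B(\tau)=b^-,\qquad\mu(\tau)=(\partial_\theta J)(e^-).$$
**It remains to find $(V,\beta)$ with $B\equiv0$.**

The functions $x,a,k,B$ of $(V,\beta,\tau)$ have uniformly bounded second derivatives. They and their first derivatives are ϑ-close to those of the model at $(V,\beta)=(0,\beta_0)$. By Lemma 5, at that point
$$a^0=r,\qquad B^0=0,\qquad\partial_\beta B^0=c\cos\tfrac\theta2,\qquad\mu^0=c'\sin\tfrac\theta2,\qquad cc'\ne0.\tag{11}$$

### Adapted domains

On the pinched contour, put $S(\tau)=x(v_+;\tau)$. This map is $C^1$-close to $\sqrt r\,\tau$, so it is bi-Lipschitz onto its image. By symmetry, $x(v_-;\tau)=S(-\tau)$.

For $T_*\le|\tau|\le2T$, the functions $S^{-1}(x(t;\tau))$ and $\tau u(t)$ agree at both $v_+$ and $v_-$. Their derivatives along $K$ differ by at most $\vartheta|t|$. With (2), this gives the key estimate
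$$|S^{-1}(x(t;\tau))-\tau u(t)|\le\vartheta|t|^2,\qquad|S^{-1}(x(t;\tau))|\le|\tau|-|t|^2.\tag{12}$$

For $T\le T'\le2T$, let $\Delta(T')$ be the Jordan domain bounded by $S(\{|\tau|=T'\})$. Put
$$A(T')=\{\sigma:\sigma\text{ and }1/\sigma\text{ lie in }\Delta(T')\},\qquad\Omega(T')=\{1/T'<|\tau|<T'\}.$$
The annulus $A(T')$ contains $\mathbb A_0$ and depends on $(V,\beta)$. Call $(V,\beta)$ *$T'$-holomorphic* if $V$ is holomorphic on $A(T')$.

For $|\tau|<T'$ we have $x(K)\subset A(T')$. This follows from (12) when $|\tau|\ge T_*$, and from $x(K)\subset\mathbb A_0$ otherwise.

So for a $T'$-holomorphic pair, the functions $B$, $\partial_\beta B$ and μ are holomorphic, and they extend by symmetry to $\Omega(T')$. The same holds for $J(W)$ when $W$ is admissible and holomorphic on $A(T')$. By the symmetries, each of $\mu B$, $\mu\,\partial_\beta B$ and $\partial_\theta J(W)$ satisfies
$$q(-\tau)=q(\tau),\qquad q(1/\tau)=-q(\tau),\qquad q\text{ is real on }|\tau|=1.\tag{13}$$

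**Lemma 6.** *Let $(V,\beta)$ be $T'$-holomorphic, and let $W\in\mathcal V$ be holomorphic on $A(T')$. Let a dot denote the derivative with respect to $V$ in the direction $W$. Then for $\frac12\le|\tau|<T'$,*
$$\mu\dot B=-\partial_\theta J(W)+\dot J\big(\partial_\theta(Be^-)\big).$$

*Proof.* The complexified Dirichlet integral is
$$\mathcal E=\frac1{2i}\oint(\Phi+\tilde\Phi)\cdot d\Psi.$$
Cauchy's theorem gives $\delta\mathcal E=\frac1i\oint\delta(\Phi+\tilde\Phi)\cdot d\Psi$. By (4), $\gamma'(x)\cdot\Psi_t=0$. Therefore
$$\delta\mathcal E=\frac1i\oint(\delta\gamma)(x)\cdot d\Psi=\frac1i\oint_{|\sigma|=1}\delta\gamma\cdot d\Psi_0+\varepsilon J(\delta\gamma).\tag{14}$$
For fixed β, the first term on the right is an exact differential. So $J(\delta\gamma)$ is a closed one-form on the parameter space.

Apply this to $\gamma=\gamma_0+\varepsilon(V_0+V+\lambda W+Be^-)$, with parameters λ and θ. We get
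$$(\partial_\theta J)(W+\dot Be^-)=\dot J\big(\partial_\theta(Be^-)\big).\qquad∎$$

## 6. Inverting the main term

**Proposition 7.** *Let ϑ be small and let $(V,\beta)$ be $T'$-holomorphic. Let $q$ be bounded and holomorphic on $\Omega(T')$ and satisfy (13). Then there are $\kappa\in\mathbb R$ and an admissible $W$, holomorphic on $A(T')$, such that*
$$-\partial_\theta J(W)+\kappa\,\mu\,\partial_\beta B=q.$$
*They satisfy $|\kappa|\le C\sup|q|$, and $|W|\le C\delta^{-2}\sup|q|$ on $A(T'-\delta)$ whenever $T\le T'-\delta<T'$.*

*Proof.* Put $[v]_p=\sup_{1\le|\tau|<T'}(T'-|\tau|)^p|v(\tau)|$. We use two real Banach spaces.

- $\mathcal X$ consists of the odd holomorphic functions $v=\sum_{j\ge3}v_j\tau^j$ on $|\tau|<T'$, with real coefficients and $[v]_2<\infty$.
- $\mathcal Z$ consists of the holomorphic functions on $\Omega(T')$ with (13) and $[q]_{3/2}<\infty$.

For $v\in\mathcal X$, the function $v\circ S^{-1}$ is holomorphic on $S(\{\frac32<|\tau|<T'\})$. Split it as $v^\sharp+v^\flat$, where $v^\sharp$ is holomorphic in $\Delta(T')$, and $v^\flat$ is holomorphic outside the inner boundary and vanishes at ∞. Define
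$$W_v(\sigma)=-iN(\sigma)\big(v^\sharp(\sigma)-v^\sharp(1/\sigma)\big),\qquad\mathcal T(v,\kappa)=-\partial_\theta J(W_v)+\kappa\,\mu\,\partial_\beta B.$$
The field $W_v$ is admissible, and $|W_v|\le C\delta^{-2}[v]_2$ on $A(T'-\delta)$. It suffices to show that $\mathcal T:\mathcal X\times\mathbb R\to\mathcal Z$ has a uniformly bounded inverse.

**The model.** Here $v^\sharp(\sigma)=v(\sigma/\sqrt r)$. By (10) and (11),
$$\mathcal T^0(v,\kappa)=\sin\tfrac\theta2\Big(c_1\kappa\cos\tfrac\theta2+c_2\sum_{\nu\ge3/2}l_\nu r^{-\nu}v_{2\nu}\cos\nu\theta\Big),\qquad c_1c_2\ne0.$$
Every $q\in\mathcal Z$ vanishes at $\tau=\pm1$. The quotient $q/\sin\frac\theta2$ is a real cosine series with half-integer frequencies, and it has comparable norm. By Lemma 1(a), the multipliers $l_\nu r^{-\nu}$ are nonzero and equal $c\,\nu^{-1/2}(1+O(1/\nu))$.

A multiplier $1+O(1/j)$ on Taylor coefficients is the identity plus convolution with an $L^2$ function. So it is bounded for each norm $[\cdot]_p$. Next, following Hardy and Littlewood, the formula
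$$j^{-1/2}=\pi^{-1/2}\int_0^\infty e^{-j\lambda}\lambda^{-1/2}d\lambda$$
shows that the multiplier $j^{-1/2}$ is bounded from $[\cdot]_p$ to $[\cdot]_{p-1/2}$ for $p>\frac12$. Its inverse is $j\cdot j^{-1/2}$, which is bounded from $[\cdot]_{3/2}$ to $[\cdot]_2$ by Cauchy's estimate. Hence $\mathcal T^0$ is an isomorphism, uniformly for $T'\in[T,2T]$.

**The perturbation.** Normalize $[v]_2=1$. On the circles $|\sigma|=\frac74\sqrt r$ and $|\sigma|=2R_0$, the function $v\circ S^{-1}$ is ϑ-close to $v(\sigma/\sqrt r)$. Cauchy's formula gives
$$|v^\flat|\le\vartheta\ \text{ on }|\sigma|\ge\tfrac{15}8\sqrt r,\qquad|v^\sharp(\sigma)-v(\sigma/\sqrt r)|\le\vartheta\ \text{ on }|\sigma|\le R_0.$$

Let $T_*\le|\tau|<T'$ and $d=T'-|\tau|$. By (12), the segment from $S^{-1}(x(t))$ to $\tau u(t)$ has length at most $\vartheta|t|^2$. On this segment $|v'|\le C(d+|t|^2)^{-3}$. Therefore
$$|W_v(x(t))|\le\frac C{(d+|t|^2)^2},\qquad|W_v(x(t))-W_v^0(x^0(t))|\le\frac\vartheta{(d+|t|^2)^2}.\tag{15}$$

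Write $k=k_1(x)+k_2$, where $k_1$ is the affine function of $x$ that agrees with $k$ at $v_+$ and $v_-$. The integral $\oint W_v\cdot k_1\,dx$ can be moved to the unit circle. It is therefore ϑ-close to its model value.

Both $k_2$ and $x_t$ vanish at $v_\pm$. The bounds in $\mathcal A$ and $\mathcal B$ give
$$|k_2x_t|\le C|t|^2,\qquad|k_2x_t-k_2^0x_t^0|\le\vartheta|t|^2.$$
Combining this with (15),
$$|J(W_v)-J^0(W_v^0)|\le\vartheta+\vartheta\int_K\frac{|t|^2\,|dt|}{(d+|t|^2)^2}\le C\vartheta\,d^{-1/2}.$$
Symmetry and the maximum principle extend this bound to $1/T_*\le|\tau|\le T_*$. Cauchy's estimate then gives
$$[\partial_\theta J(W_v)-\partial_\theta J^0(W_v^0)]_{3/2}\le C\vartheta.$$

Also $\mu\,\partial_\beta B$ is uniformly ϑ-close to its model. Thus $\|\mathcal T-\mathcal T^0\|\le C\vartheta$, and a Neumann series inverts $\mathcal T$. ∎

## 7. Proof of the Theorem

### Newton's iteration

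Put $\delta_j=2^{-j-2}$, $T_0=2T$ and $T_{j+1}=T_j-2\delta_j$. Start from $(V,\beta)=(0,\beta_0)$.

Suppose that the $j$-th pair is $T_j$-holomorphic. Let $A_j(\cdot)$ be its annuli, and put $\epsilon_j=\sup_{\Omega(T_j)}|B|$. Apply Proposition 7 with $q=-\mu B$.

Multiply the resulting $W$ by a symmetric cutoff that equals 1 on $A_j(T_j-\delta_j)$ and is supported in $A_j(T_j-\delta_j/2)$. Since $S$ is bi-Lipschitz, Cauchy's estimates give a field $\hat W\in\mathcal V$ with
$$\|\hat W\|_{\mathcal V}+|\kappa|\le C\delta_j^{-12}\epsilon_j.$$
The next pair is $(V+\hat W,\beta+\kappa)$.

This step changes $S$ by at most $C\delta_j^{-12}\epsilon_j$. If $\delta_j^{-13}\epsilon_j$ is small, then
$$A_{j+1}(T_{j+1})\subset A_j(T_j-\delta_j).$$
So the new pair is $T_{j+1}$-holomorphic.

On $|\tau|=T_{j+1}$ we have $|\mu|\ge c$ and $|\partial_\theta B|\le C\delta_j^{-1}\epsilon_j$. Lemma 6, with $T'=T_j-\delta_j$, gives
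$$|B+\dot B+\kappa\,\partial_\beta B|\le C\delta_j^{-13}\epsilon_j^2$$
on this circle. Taylor's formula, symmetry and the maximum principle now yield
$$\epsilon_{j+1}\le C\delta_j^{-24}\epsilon_j^2.$$

The constants do not depend on η or ε. By (11), $\epsilon_0$ is as small as we please if we choose first $\eta\ne0$ and then $\varepsilon\ne0$ small. With such a choice, $\epsilon_j\to0$ doubly exponentially, and $\sum\delta_j^{-13}\epsilon_j$ is as small as we please. So every step is justified.

The pairs converge in $\mathcal V\times\mathbb R$ to a pair $(V,\beta)$ close to $(0,\beta_0)$. For this pair $B=0$ on $|\tau|=1$.

### The curve

Put $\gamma=\gamma_0+\varepsilon(V_0+V)$ and $\Gamma=\gamma(\{|\sigma|=1\})$. The map γ is holomorphic on $\mathbb A_0$, real on the unit circle, and $C^1$-close to $\gamma_0$. So it is a regular real-analytic closed curve.

The nearest-point projection makes it a double covering of $\Gamma_0$. The two points over $\gamma_0(\sigma)$ have normal coordinates
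$$\pm\varepsilon V_0(\sigma)+O\big(|\varepsilon|(\|V\|+|\varepsilon|)\big).$$
They are distinct because $V_0$ has no zeros. So Γ is a Jordan curve.

### The discs

Let $|\tau|=1$ and use the round contour. The symmetries show that $a$ is real and that $|x|=1$ on $|t|=1$. Since $x$ is $C^1$-close to $\sigma(t)$, it is an orientation-preserving diffeomorphism of the circle. Put
$$Z_\tau(t)=\Phi(t)+\tilde\Phi(1/\bar t),\qquad|t|\le1.$$
This map is harmonic. Since $b=0$, its boundary values are $\gamma(x(t))$. So it is real-valued and spans Γ. It is conformal because $\partial_tZ_\tau=\Phi_t$ is null.

For the trivial disc, $t^{-1}\Phi_t$ has no zeros on $\overline{\mathbb D}$, and this persists for small ε. So $t=0$ is the only branch point, and it is simple.

Since $Z_{-\tau}(t)=Z_\tau(-t)$, the family
$$X_\theta(t)=Z_\tau(t/\tau)$$
is 2π-periodic and real-analytic in θ. The curve γ does not depend on θ, so (14) shows that the area is constant.

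Finally, suppose that $Z_\tau$ and $Z_{\tau'}$ are equivalent. The automorphism relating them preserves the boundary orientation and fixes the branch point, so it is a rotation. Hence the means of $x^2$ over $|t|=1$ agree for τ and $\tau'$. This mean is a function of $\tau^2$ that is $C^1$-close to $r\tau^2$, so it is injective in $\tau^2$. Therefore $\tau^2=\tau'^2$, and the discs $X_\theta$ are pairwise inequivalent. ∎
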